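\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,enumitem,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rms}[1]{{\left\vert\kern-0.25ex\left\vert\kern-0.25ex\left\vert #1
  \right\vert\kern-0.25ex\right\vert\kern-0.25ex\right\vert}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\MG}{MG}
\allowdisplaybreaks

\begin{document}
\title{Agglomeration-based multigrid solves nonsymmetric\\
diagonally dominant systems in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
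\maketitle

\begin{abstract}
We construct and analyse a randomized agglomeration-based multigrid scheme for
linear systems whose matrix is diagonally dominant by rows and by columns. This
class contains the Laplacians of all Eulerian directed graphs. For a matrix of
order $n$ with $m$ nonzero entries, we prove that the scheme reaches relative
accuracy $\varepsilon$ in the energy norm, in mean square, with
$O(m\log(1/\varepsilon))$ expected operations. The count includes the
construction of all coarse levels, and nothing is assumed about symmetry,
sparsity pattern or conditioning. The best earlier bound known to us is of order
$m\log^3n+n\log^6n$. As an application, lowest order Virtual Element
discretizations of advection--diffusion problems with bounded mesh P\'eclet
number are solved at linear cost in two and three dimensions, on graded polytopal
meshes and with arbitrary coefficient jumps.
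\end{abstract}

\noindent\textbf{Keywords}: multigrid algorithms, agglomeration, diagonally
dominant matrices, directed Laplacians, virtual element method

\medskip
\noindent\textbf{AMS}: 65F10, 65N55, 65N30, 68W20

\section{Introduction}
Agglomeration supplies a multigrid method with coarse levels when only a fine
mesh is given. It is especially attractive for discretizations that accept
general polytopes, such as the Virtual Element Method (VEM) \cite{vem}.
Antonietti, Berrone, Busetto and Verani \cite{abbv} proved uniform convergence of
agglomeration-based two-level, W-cycle and V-cycle schemes for the lowest order
VEM. Their theory concerns the Poisson problem on a convex polygon. It assumes
that the agglomerates are shape-regular and quasi-uniform on every level, which,
as they observe, a coarsening algorithm need not deliver. Recent results for
other discretizations \cite{bm1,bm2} also rest on assumptions about the
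agglomerated meshes. The question behind these works is whether a multigrid
solver can build its own hierarchy and provably run in linear time, with no
assumption on that hierarchy. Diagonally dominant matrices are the standard
algebraic setting for this question, and advection--diffusion problems are a main
source of nonsymmetric ones; see \cite[Sections 2.1 and 2.2]{simons}.

For symmetric diagonally dominant matrices of order $n$ with $m$ nonzeros,
Spielman and Teng \cite{st} obtained nearly linear time. Jambulapati and Sidford
\cite{js} reduced the cost to $O(m(\log\log n)^{O(1)}\log(1/\varepsilon))$, and
Koutis and Miller \cite{km} reached linear time for planar graphs. The
nonsymmetric case has remained much further from linear. Its central problem is
the Laplacian of an Eulerian directed graph, to which stationary distributions,
hitting times and personalized PageRank reduce \cite{ckppsv}. Almost linear time
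was reached in \cite{ckpprsv} and nearly linear time in \cite{ckkpprs}. The best
bound known to us is due to Jambulapati, Sachdeva, Sidford, Tian and Zhao
\cite{jsstz}, who build on the work of Peng and Song \cite{ps}. At fixed accuracy
and up to powers of $\log\log n$, it is $O(m\log^3n+n\log^6n)$.

In this paper we remove all of these logarithmic factors. We prove that every
system that is diagonally dominant by rows and columns can be solved with
$O(m\log(1/\varepsilon))$ expected operations (Theorem~\ref{thm:main}). We deduce
a solver of linear cost for the VEM that needs neither coarse meshes, nor
quasi-uniformity, nor elliptic regularity (Theorem~\ref{thm:vem}).

Three difficulties have to be overcome. First, agglomeration reduces the number
of unknowns, but need not reduce the number of nonzeros. We therefore do not
assemble the coarse matrices. Most of their entries stay in an implicit
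structure, called a tower, and coarse residuals are computed by sampling. Second,
sampling the entries of a nonsymmetric matrix destroys the balance between
inflow and outflow, and the resulting error is not controlled by the energy. We
route all flow exactly through the tower and sample only short closed cycles.
Third, nonsymmetric Schur complements can have much more energy than the fine
matrix. Coarse problems must then be solved accurately, whereas random
agglomerates are good only on average. We add to the matrix a small multiple of
the energy of the whole tower. This perturbation is small in expectation, and
after it has been added all coarser levels satisfy deterministic estimates.

Several ingredients come from earlier work. Preconditioners that are good in
expectation appear in \cite{ckmpprx,js}. Adding symmetric weight in order to
absorb a crude change of the directed part is the partial symmetrization of
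Kyng, Meierhans and Probst Gutenberg \cite{kmp}. Cycles are used to preserve
degrees in \cite{cycles}, and strongly dominant blocks are eliminated in
\cite{klpss,ps}. Our agglomeration uses random centres as in \cite{bs}, growing
coarsening ratios as in \cite{andoni}, and a sampling estimate in the spirit of
\cite{kkt}. The passage from element matrices to a graph follows \cite{bhv}.
Apart from textbook facts, the only results used without proof are two data
structures, stated in Section~\ref{sec:coarse}.

The paper is organized as follows. Section~\ref{sec:model} describes the problem
and states the main results. Section~\ref{sec:alg} defines the multigrid
algorithm. Its coarsening strategy is constructed in Section~\ref{sec:coarse} and
its transfer operators in Section~\ref{sec:transfer}. We analyse convergence in
Section~\ref{sec:conv} and cost in Section~\ref{sec:cost}.
Section~\ref{sec:concl} discusses the limits of the result.

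We identify a matrix $M$ with the bilinear form $M(x,y)=y^TMx$. If $W$ is
symmetric positive semidefinite, we write $\|x\|_W^2=W(x,x)$, and $\preceq$
denotes the order of quadratic forms. For a random vector we set
$\rms{x}_W=(\E\|x\|_W^2)^{1/2}$. The notation $x\lesssim y$ means $x\le Cy$ with
$C$ independent of the matrix, of the level and of the final accuracy. If $M$ has
positive definite symmetric part $W$, then testing $Mx=g$ with $x$ gives
\begin{equation}\label{eq:lax}
\|M^{-1}g\|_W\le\|g\|_{W^{-1}}.
\end{equation}

\section{Model problem}\label{sec:model}
\subsection{The algebraic problem}
Let $A=(a_{uv})\in\R^{n\times n}$, and let $m\ge2$ be an upper bound for both $n$
and the number of nonzero entries. We make the following assumptions.
\begin{description}
\item[A1.] For every $u$ we have $a_{uu}\ge\sum_{v\ne u}|a_{uv}|$ and
$a_{uu}\ge\sum_{v\ne u}|a_{vu}|$.
\item[A2.] The nonzero off-diagonal entries, and the nonzero differences between
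the two sides of the inequalities in A1, have modulus in $[2^{-m^c},2^{m^c}]$
for a fixed constant $c$.
\end{description}
Assumption A2 says that binary exponents fit in a bounded number of machine
words. It is used only to sort exponents in linear time. We work on a random
access machine with words of $\Theta(\log m)$ bits and exact real arithmetic.
Arithmetic operations, comparisons, the computation of
$\lfloor\log_2t\rfloor$, and drawing a uniform random real or index have unit
cost.

\begin{theorem}\label{thm:main}
Let $A$ satisfy A1 and A2, and let $U=(A+A^T)/2$. There is a randomized algorithm
that, given $A$, a vector $g=Ax^*$ and $\varepsilon\in(0,1/2]$, returns $x$ with
\[
\E\|x-x^*\|_U^2\le\varepsilon^2\|x^*\|_U^2 .
\]
Its expected number of operations is at most $Cm\log(1/\varepsilon)$, where $C$
depends only on $c$.
\end{theorem}

\begin{remark}
The matrix may be singular. Eulerian Laplacians are the matrices with nonpositive
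off-diagonal entries and equality throughout A1. By Markov's inequality, relative
error $\varepsilon$ is attained with probability $1-\eta$ at expected cost
$O(m\log(1/(\varepsilon\eta)))$.
\end{remark}

We describe matrices by graphs. Let $V$ be a finite set and let $o\notin V$ be a
ground vertex. Vectors $x\in\R^V$ are extended by $x_o=0$. A \emph{network} $G$
on $V$ is a list of $|G|$ arcs $e=(u,v)$, with ends in $V\cup\{o\}$ and weights
$c_e>0$. An \emph{edge} of weight $w$ is a pair of opposite arcs of weight $w$.
The sum of two networks is the union of their lists. We set
\[
U_G(x,y)=\frac12\sum_{e=(u,v)}c_e(x_u-x_v)(y_u-y_v),\qquad
S_G(x,y)=\frac12\sum_{e=(u,v)}c_e(x_uy_v-x_vy_u),
\]
and $L_G=U_G+S_G$. Thus $L_G$ is the diagonal matrix of the averages of outgoing
and incoming weight, minus the weighted adjacency matrix. The divergence
$\dv G(u)$ is the outgoing minus the incoming weight at $u$. If it vanishes, $G$
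is \emph{balanced} at $u$, and
\begin{equation}\label{eq:row}
(L_Gx)_u=\sum_{e=(u,v)}c_e(x_u-x_v).
\end{equation}
Merging parallel arcs and dropping loops changes neither the forms nor the
divergence.

A \emph{detour of length $k$} for an arc $e=(u_0,u_k)$ is a network of $k$ arcs
$(u_0,u_1),\dots,(u_{k-1},u_k)$, all of weight $c_e$. Vertices may repeat.

\begin{lemma}\label{lem:path}
Let $\omega$ be a detour of length $k$ for $e$, and let $Q=U_\omega$. Then $e$
and $\omega$ have the same divergence, $U_e\preceq kQ$, and
\[
|(S_e-S_\omega)(x,y)|\le k\|x\|_Q\|y\|_Q,\qquad
|(L_e-L_\omega)(x,y)|\le2k\|x\|_Q\|y\|_Q .
\]
\end{lemma}
\begin{proof}
The first claim is clear, and the second is the Cauchy--Schwarz inequality. Put
$\xi_i=x_{u_i}-x_{u_{i-1}}$ and $\eta_i=y_{u_i}-y_{u_{i-1}}$. Expanding gives
$(S_\omega-S_e)(x,y)=\frac{c_e}2\sum_{l<i}(\xi_l\eta_i-\xi_i\eta_l)$. Its modulus
is at most $\frac{c_e}2\sum_l|\xi_l|\sum_i|\eta_i|\le k\|x\|_Q\|y\|_Q$. The last
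claim follows since $-Q\preceq U_e-Q\preceq(k-1)Q$.
\end{proof}

\begin{lemma}\label{lem:reduce}
It suffices to prove Theorem~\ref{thm:main} for $A=L_X$, where the network $X$ is
balanced everywhere and $U_X$ is positive definite.
\end{lemma}
\begin{proof}
We use Gremban's doubling \cite{gremban}. Write $A=A_-+A_+$, where $A_+$ contains
the positive off-diagonal entries. The matrix
$\widehat A=\left(\begin{smallmatrix}A_-&-A_+\\-A_+&A_-\end{smallmatrix}\right)$
satisfies A1 and A2, and it maps $(x^*,-x^*)$ to $(g,-g)$. Its quadratic form at
$(z+x,z-x)$ equals $2A(x,x)+2(A_--A_+)(z,z)$, and both terms are nonnegative.
Hence an approximate solution $(y_1,y_2)$ for $\widehat A$ gives the approximate
solution $(y_1-y_2)/2$ for $A$, with no larger relative error.

We may thus assume $a_{uv}\le0$ for $u\ne v$. Give the arc $(u,v)$ the weight
$-a_{uv}$, give $(u,o)$ the $u$-th row sum, and give $(o,u)$ the $u$-th column
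sum. The resulting network is balanced and its matrix is $A$. If a connected
component does not contain $o$, its indicator vector is in the kernels of $A$ and
$U$. We may then assume that $x^*$ vanishes at one of its vertices, and we
identify that vertex with $o$. After this, $U_X$ is positive definite.
\end{proof}

\subsection{The virtual element problem}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded polytopal domain. We consider
\[
-\nabla\cdot(\mu\nabla u)+\mathbf w\cdot\nabla u=f\ \text{ in }\Omega,\qquad
u=0\ \text{ on }\partial\Omega,
\]
where $\mathbf w$ is Lipschitz and divergence-free. We take a conforming
tessellation into $N$ polytopes $E$ of diameter $\delta_E$, on each of which
$\mu$ is a constant $\mu_E>0$. Faces are segments or triangles, and coplanar
faces are allowed. A lowest order virtual function $v$ is determined by its
values at the vertices $\mathbf x_i$ and is linear on each face. Its projection
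$\Pi v\in\mathbb P_1(E)$ is defined by
$\nabla\Pi v=|E|^{-1}\int_{\partial E}v\,\mathbf n$ and
$\int_{\partial E}(v-\Pi v)=0$. We use the diffusion form of \cite{vem,abbv} and
an advection form with a boundary correction, in the manner of \cite{bdlv}:
\begin{align*}
a_E(u,v)&=\mu_E|E|\,\nabla\Pi u\cdot\nabla\Pi v
 +\mu_E\delta_E^{d-2}\sum_{\mathbf x_i\in\partial E}
 (u-\Pi u)(\mathbf x_i)\,(v-\Pi v)(\mathbf x_i),\\
b_E(u,v)&=\int_E(\mathbf w\cdot\nabla\Pi u)\,\Pi v
 +\int_{\partial E}(\mathbf w\cdot\mathbf n)(u-\Pi u)\,\Pi v .
\end{align*}
The stiffness matrix on the interior vertices is $A_h=U_h+S_h$, where
$U_h=\sum_Ea_E$ and $S_h(u,v)=\frac12\sum_E(b_E(u,v)-b_E(v,u))$.
\begin{description}
\item[A3.] There are constants $q$ and $c$ such that every element has at most
$q$ vertices and satisfies $|E|\ge\delta_E^d/q$,
$\ \delta_E\|\mathbf w\|_{L^\infty(E)}\le q\mu_E$ and
$|\log(\mu_E\delta_E^{d-2})|\le N^c$.
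\end{description}
The bound on the mesh P\'eclet number holds automatically if $\mu_E$ includes the
usual artificial diffusion $\delta_E\|\mathbf w\|_{L^\infty(E)}$.

\begin{theorem}\label{thm:vem}
Under A3, given the element matrices, $g=A_hu_h$ and $\varepsilon\in(0,1/2]$, one
can compute $v$ with $\rms{v-u_h}_{U_h}\le\varepsilon\|u_h\|_{U_h}$ in
$CN\log(1/\varepsilon)$ expected operations. The constant $C$ depends only on $q$
and $c$.
\end{theorem}

\section{Multigrid algorithm}\label{sec:alg}
Passing to a coarser level involves an agglomeration and an elimination. We state
their properties here and construct them in the next two sections. Throughout,
\[
\gamma=2^9,\qquad\beta=8\gamma .
\]

\begin{definition}[Tower]
A tower over a network $X$ on $V$ consists of sets
$V\cup\{o\}=C_0\supseteq C_1\supseteq\cdots$, eventually empty, and of networks
$P_a$ and $\Lambda_a$ with all ends in $C_a$, where $P_0=X$. Each arc $e$ of
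$P_a$ is assigned a detour of length at most three, whose form $U$ is denoted by
$Q_{e,a}$. Up to merging parallel arcs and dropping loops, $\Lambda_a+P_{a+1}$
must consist of these detours and of some additional edges. We call $a$ the
\emph{age}, and we set
\[
T_a=U_{\Lambda_a}+U_{P_{a+1}},\qquad
H_a=\sum_{b\ge a}\gamma^{-b}T_b,\qquad
D_a=S_{P_a}-S_{\Lambda_a}-S_{P_{a+1}} .
\]
\end{definition}
The arcs of $P_a$ are those that are still implicit at age $a$, and the arcs of
$\Lambda_a$ become explicit at that age. Since $\sum_eQ_{e,a}\preceq T_a$,
Lemma~\ref{lem:path} gives
\begin{equation}\label{eq:tower}
\dv P_a=\dv(\Lambda_a+P_{a+1}),\qquad U_{P_a}\preceq3T_a,\qquad
|D_a(x,y)|\le3\|x\|_{T_a}\|y\|_{T_a}.
\end{equation}

\begin{proposition}[Agglomeration]\label{prop:tower}
Let $R\ge1$ and $1/\rho\ge3\gamma$ be integers. Let $X$ be a network on $V$ whose
arcs are sorted by $\lfloor\log_2c_e\rfloor$, and put $n_X=|V|+1$. With
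$O(|X|+n_X)$ expected operations one can draw a tower over $X$ with the following
properties. Hidden constants depend only on $R$ and $\rho$.
\begin{description}
\item[H1.] $\E H_0\preceq2^9(R+1)\,U_X$.
\item[H2.] $Q_{e,a}\preceq3(3\gamma\rho)^aH_a$ for every $a$ and every arc $e$ of
$P_a$.
\item[H3.] $\E|C_a|\le(R+1)\rho^an_X$ and $\E|\Lambda_a|\lesssim\rho^an_X$. For
$a=0$ the second bound excludes a set of arcs with both ends in $C_1$, whose
expected number is at most $2^{-R}|X|+O(n_X)$.
\item[H4.] The networks $\Lambda_a$ are stored explicitly and always have
$O(|X|+n_X)$ arcs. The arcs of $P_a$ are copies of distinct arcs of $X$, with
displaced ends. Given $e\in X$, one can find its copy in $P_a$ (if any) and its
detour in $O(a+1)$ operations. Only $O(\log(|X|+2))$ sets $C_a$ are nonempty.
\end{description}
\end{proposition}

\begin{proposition}[Elimination]\label{prop:elim}
Let $R\ge1$ be an integer and let $\zeta,\varepsilon_0\in(0,1/2]$. Let $G$ be a
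network on $V$ that is balanced on $V\setminus\Xi$, for some $\Xi\subseteq V$,
and let $k$ be the number of arcs with an end in $V\setminus\Xi$. Let $Y$ be a
matrix supported on $\Xi\times\Xi$ with positive semidefinite symmetric part.
Assume that the symmetric part $W$ of $M=L_G+Y$ is positive definite.

Without access to $Y$, one can compute a set $\Xi\subseteq V'\subseteq V$, a
network $G'$ on $V'$ with $\dv G'=\dv G$, and linear maps
$\Res:\R^V\to\R^{V'}$ and $\Pro:\R^V\times\R^{V'}\to\R^V$ such that
\begin{equation}\label{eq:elimsize}
|V'|\le2^{-R}|V|+|\Xi|+\zeta k,\qquad |G'|\le|G|+O(k).
\end{equation}
The symmetric part $W'$ of $M'=L_{G'}+Y$ is positive definite. For all $g$ and
$y$, with $x^*=M^{-1}g$ and $y^*=M'^{-1}\Res(g)$,
\begin{equation}\label{eq:elimerr}
\begin{aligned}
\|y^*\|_{W'}&\le4^{16R}\|x^*\|_W,\\
\|\Pro(g,y)-x^*\|_W&\le2^{16R}\|y-y^*\|_{W'}+8^{16R}\varepsilon_0\|x^*\|_W .
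\end{aligned}
\end{equation}
The construction and each evaluation of $\Res$ or $\Pro$ cost $O(|G|+|V|)$
operations. If all weights of $G$ satisfy $|\log_2c_e|\le h$, then those of $G'$
satisfy $|\log_2c_e|\lesssim h+1$. Hidden constants depend only on $R$, $\zeta$
and $\varepsilon_0$.
\end{proposition}

\paragraph{Parameters.}
For an integer $R\ge3$ we set
\begin{gather*}
K=2^{R-2},\qquad\sigma=\frac{2^{-15}}{R+1},\qquad\alpha=\frac9\sigma,\qquad
\kappa=\frac{\alpha\beta}\sigma,\qquad\rho=\frac1{48\beta^2\gamma^2(R+1)K},\\
\varepsilon_0=\frac{8^{-16R}}{32\kappa},\qquad\tau=\frac{\varepsilon_0}{8\kappa},
\qquad p=\lceil\log_2(2/\varepsilon_0)\rceil,\qquad
\nu=\lceil4\kappa\ln(16\kappa)\rceil .
\end{gather*}
Here $K$ will be the coarsening ratio and $p\nu$ the number of recursive calls.
Since $p\nu=O(R^3\log R)$, we can fix an absolute constant $R$ such that
\begin{equation}\label{eq:index}
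p\nu\le\tfrac12\sqrt K .
\end{equation}
The absolute constant $\zeta$ is chosen in Lemma~\ref{lem:size}. None of the
parameters above depends on it. The maximal depth is
$J=\lceil8\log m/\log K\rceil$.

\paragraph{Levels.}
A level of depth $j$ consists of a set $V_j$, a network $X_j$ on $V_j$, and one
tower for each $i<j$. Objects of tower $i$ carry a superscript $i$. In every
formula involving $i$ and $j$ we write $a=j-i$ for its age. The level matrix is
\begin{equation}\label{eq:level}
L_j=L_{X_j}+\sum_{i<j}Y^i_a,\qquad Y^i_a=S_{P^i_a}+\alpha\beta^aH^i_a .
\end{equation}
We maintain three invariants: $C^i_a\subseteq V_j\cup\{o\}$ for all $i<j$; the
network $X_j+\sum_{i<j}P^i_a$ is balanced; and the symmetric part $U_j$ of $L_j$
is positive definite. The finest level has depth $0$ and is given by
Lemma~\ref{lem:reduce}.

To \emph{coarsen} a level, we draw a new tower over $X_j$ by
Proposition~\ref{prop:tower} and give it the index $j$. For every $i\le j$ put
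$\lambda_a=\alpha\beta^{a+1}\gamma^{-a}\ge3$. We replace each arc of
$\Lambda^i_a$, of weight $c_e$, by the same arc with weight $(\lambda_a+1)c_e/2$
and the opposite arc with weight $(\lambda_a-1)c_e/2$. This multiplies the form
$U$ by $\lambda_a$, and preserves $S$ and the divergence. Let $G$ be the sum of
the resulting networks, and set
\begin{equation}\label{eq:M}
\widehat L=L_j+\sigma H^j_0,\qquad M=L_G+\sum_{i\le j}Y^i_{a+1},\qquad
\Xi=V_j\cap\bigcup_{i\le j}C^i_{a+1}.
\end{equation}
By \eqref{eq:tower}, $G+\sum_{i\le j}P^i_{a+1}$ is balanced, so $G$ is balanced
on $V_j\setminus\Xi$. Lemma~\ref{lem:compare} below shows that the symmetric part
of $M$ is positive definite. Proposition~\ref{prop:elim} therefore applies. We
take $V_{j+1}=V'$ and $X_{j+1}=G'$, with parallel arcs merged. Then $L_{j+1}=M'$,
and the three invariants hold at depth $j+1$.

\paragraph{Sampled products.}
For a tower over a network $X$ we have
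\begin{equation}\label{eq:expand}
S_{P_a}=\sum_{b\ge a}(S_{\Lambda_b}+D_b),\qquad
H_a=\sum_{b\ge a}\gamma^{-b}(U_{\Lambda_b}+U_{P_{b+1}}).
\end{equation}
Let $Z$ be $U_{P_b}$ or $D_b$, with $C_b\ne\emptyset$. Then $Z=\sum_{e\in X}Z_e$,
where $Z_e=0$ if $e$ has no copy in $P_b$. Otherwise $Z_e$ is, respectively, the
form $U$ of the copy, or the difference between the forms $S$ of the copy and of
its detour. We approximate $Zx$ by
\begin{equation}\label{eq:sample}
\frac{|X|}{k_b}\sum_{l=1}^{k_b}Z_{e_l}x,\qquad
k_b=\big\lceil27(8\alpha/\tau)^2(4K)^{-b}|X|\big\rceil,
\end{equation}
where the $e_l$ are fresh, independent and uniform in $X$. We write $[L_jx]$ and
$[\widehat Lx]$ for the products evaluated through \eqref{eq:expand} and
\eqref{eq:sample}. The terms involving $X_j$ and the $\Lambda_b$ are computed
exactly.

\begin{algorithm}[ht]
\caption{Multigrid cycle on a level of depth $j$: \ $x=\MG(j,g)$}\label{alg:mg}
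\begin{enumerate}
\item If $V_j=\emptyset$, return. If $j=J$, assemble $L_j$ and return $L_j^{-1}g$.
\item Set $x=0$ and repeat $p$ times:
 \begin{enumerate}[label=(\alph*)]
 \item set $r=g-[L_jx]$;
 \item coarsen the level, using a newly drawn tower over $X_j$;
 \item set $z=0$ and repeat $\nu$ times:
 \[
 s=r-[\widehat Lz],\qquad y=\MG(j+1,\Res(s)),\qquad z\leftarrow z+\Pro(s,y);
 \]
 \item set $x\leftarrow x+z$.
 \end{enumerate}
\item Return $x$.
\end{enumerate}
\end{algorithm}

The cycle is given in Algorithm~\ref{alg:mg}. A call at depth $j$ redraws only
the tower over $X_j$. The older towers are too expensive to redraw at that depth,
and they stay fixed.

\section{Coarsening strategy}\label{sec:coarse}
In this section we prove Proposition~\ref{prop:tower}. We first describe a
\emph{round}, which builds a tower over a part of $X$ and rejects the other arcs.
We then deal with the arcs that are rejected $R$ times.

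\subsection{One round of agglomeration}
Put $\hat c_e=2^{\lfloor\log_2c_e\rfloor}$, so that $\hat c_e\le c_e<2\hat c_e$.
A round proceeds in stages $i=0,1,\dots$, with parameters
\[
q_i=\tfrac12\rho^{4i+2},\qquad t_i=q_i^{-2},\qquad s_i=2^{i+3}t_i,\qquad
\Gamma_i=\rho^{-i^2}.
\]
Stage $i$ starts from a set of nodes $N_i\subseteq V\cup\{o\}$ and a partial map
$\pi_i:V\cup\{o\}\to N_i$, whose fibres are the agglomerates. Initially
$N_0=V\cup\{o\}$ and $\pi_0$ is the identity. The stage assigns to each node $z$
a threshold $\theta_i(z)\ge0$ and, if the threshold is positive, a parent
$p_i(z)\in N_i$. Then $N_{i+1}$ is the range of $p_i$, and
$\pi_{i+1}=p_i\circ\pi_i$.

Each arc has two \emph{ends}. An end at the vertex $u$ belongs to the node
$\pi_i(u)$, if this is defined, and $\vol_i(z)$ is the number of ends belonging
to $z$. An arc $e=(u,v)$ is \emph{live} at stage $i$ if
$\hat c_e\le\min\{\theta_l(\pi_lu),\theta_l(\pi_lv)\}$ for all $l<i$. Its
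\emph{position} is then $(\pi_iu,\pi_iv)$. An end is \emph{useful} if its arc is
live and the position is not a loop. The \emph{target} of a useful end is the
node to which the other end belongs. Stage $i$ consists of three steps.
\begin{enumerate}
\item A node with $\vol_i(z)<\Gamma_i$ receives threshold $0$ and an empty list.
\item Every other node $z$ draws $s_i$ of its ends, uniformly and independently.
The score of a target is the largest $\hat c_e$ among the useful samples with
that target. If at least $t_i$ targets occur, $z$ lists $t_i$ targets of highest
score, and $\theta_i(z)$ is the lowest listed score. Otherwise $z$ lists all
targets that occur, and $\theta_i(z)=0$.
\item Every node is marked independently with probability $q_i$. If
$\theta_i(z)>0$, then $p_i(z)$ is chosen uniformly among the marked nodes in the
list of $z$. If there is none, $p_i(z)=z$.
\end{enumerate}
Once $\Gamma_i>2|X|$, the set $N_{i+1}$ is empty and the construction stops.
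Since $(1-q_i)^{t_i}\le1/(q_it_i)=q_i$, we have $\E|N_{i+1}|\le2q_i\E|N_i|$.
Hence
\begin{equation}\label{eq:nodes}
\E|N_i|\le\rho^{2i^2}n_X .
\end{equation}

Let $i(e)$ be the last stage at which $e$ is live. Arcs with the same last stage
$i$ and the same position $(z,z')$ at that stage, with $z\ne z'$, form a
\emph{group}. A group is \emph{listed} if one of $z,z'$ lists the other at stage
$i$. We \emph{reject} all arcs of the unlisted groups. In a listed group we
reject the arcs whose weight exceeds $1/\Gamma_i$ times the total weight of the
group. All other arcs are \emph{accepted}, including those whose last position is
a loop.

\begin{lemma}\label{lem:reject}
The expected number of rejected arcs is at most $|X|/2+O(n_X)$.
\end{lemma}
\begin{proof}
Call a useful end belonging to $z$ \emph{stray} at stage $i$ if
$\hat c_e>\theta_i(z)$ and its target has no score larger than $\theta_i(z)$.
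Every target with a score larger than $\theta_i(z)$ is listed. An arc of an
unlisted group therefore has a stray end at its last stage.

Fix the earlier stages and a node $z$ with $\vol_i(z)\ge\Gamma_i$. Draw $s_i+1$
ends, and call a sample pivotal if it is stray with respect to the other $s_i$
samples. A pivotal sample has a strictly larger $\hat c_e$ than every other
sample with the same target, so pivotal samples have distinct targets. If there
were $t_i+1$ of them, the threshold computed without the lightest one would be at
least its value $\hat c_e$, which is a contradiction. By exchangeability, the
last sample is pivotal with probability at most $t_i/(s_i+1)\le2^{-i-3}$. This
probability is the expected fraction of stray ends of $z$. Summing over such
nodes and over all stages gives at most $2|X|\sum_i2^{-i-3}=|X|/2$ stray ends in
expectation.

The nodes with $\vol_i(z)<\Gamma_i$ have at most $\Gamma_i|N_i|$ ends in total.
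There are at most $2t_i|N_i|$ listed groups at stage $i$, and each loses fewer
than $\Gamma_i$ arcs. By \eqref{eq:nodes}, these contributions have expectation
at most $n_X\sum_i(2t_i+1)\rho^{i^2}\lesssim n_X$.
\end{proof}

Let $P^{(i)}$ consist of the accepted arcs that are live at stage $i$, placed at
their positions. Such an arc $e=(u,v)$ is assigned the detour
\[
\pi_iu\to\pi_{i+1}u\to\pi_{i+1}v\to\pi_iv\qquad\text{if }i(e)>i,
\]
and it is its own detour if $i(e)=i$. The middle arcs of the detours of the first
kind form $P^{(i+1)}$. All other arcs of the detours form $\Lambda^{(i)}$, after
merging parallel arcs and dropping loops. We add two kinds of edges to
$\Lambda^{(i)}$:
\begin{itemize}
\item an edge $\{z,p_i(z)\}$ of weight $2\vol_i(z)\theta_i(z)$ for each node that
has a parent;
\item an edge at the position of each listed group of stage $i$, with the total
weight of that group.
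\end{itemize}
Finally we pass from stages to ages. For $i=\lceil\sqrt a\,\rceil$ we set
$C_a=N_i$ and $P_a=P^{(i)}$. If $a=i^2$, we take $\Lambda_a=\Lambda^{(i)}$ and the
detours above. Otherwise $P_{a+1}=P_a$, each arc is its own detour, and
$\Lambda_a$ is empty. This defines a tower over the accepted arcs.

\begin{lemma}\label{lem:round}
This tower satisfies H2. Moreover, $\E H_0\preceq2^9U_X$,
$\ \E|C_a|\le\rho^an_X$ and $\E|\Lambda_a|\lesssim\rho^an_X$.
\end{lemma}
\begin{proof}
The two size bounds follow from \eqref{eq:nodes}, since
$|\Lambda^{(i)}|\le10t_i|N_i|$ and $t_i\rho^{i^2}\lesssim1$.

To bound the energy, fix $x$ and put
\[
\Psi_i=\sum_{e=(u,v)\text{ live at }i}c_e(x_{\pi_iu}-x_{\pi_iv})^2,\qquad
\Phi_i=\sum_{z:\,\theta_i(z)>0}\vol_i(z)\theta_i(z)(x_z-x_{p_i(z)})^2 .
\]
Condition on the earlier stages and on the samples of stage $i$. By symmetry,
each of the $t_i$ nodes listed by $z$ becomes its parent with probability at most
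$1/t_i$. Each is the target of a sample of weight at least $\theta_i(z)$. The
conditional mean of the term of $z$ in $\Phi_i$ is thus at most $\vol_i(z)/t_i$
times the sum of $c_e(x_{\pi_iu}-x_{\pi_iv})^2$ over the useful samples of $z$.
Each end of $z$ is drawn $s_i/\vol_i(z)$ times on average, so
\[
\E\Phi_i\le2(s_i/t_i)\,\E\Psi_i=2^{i+4}\,\E\Psi_i .
\]
The ends of $z$ whose arcs remain live at stage $i+1$ have total weight at most
$2\vol_i(z)\theta_i(z)$. Consequently
\[
\Psi_{i+1}\le3\Psi_i+6\Phi_i,\qquad
\|x\|^2_{T_{i^2}}\le3\Phi_i+\tfrac32\Psi_i+\tfrac12\Psi_{i+1}\le3\Psi_i+6\Phi_i .
\]
The common right-hand side has mean at most $2^{i+7}\E\Psi_i$. Since
$\Psi_0=2\|x\|^2_{U_X}$ and $\sum_{l=0}^i(l+7)\le8i^2+7$, we obtain
$\E T_{i^2}\preceq2^{8i^2+8}U_X$. If $i^2<a<(i+1)^2$, then
$T_a=U_{P^{(i+1)}}\preceq T_{i^2}$. Hence $\E T_a\preceq2^{8a+8}U_X$ for all $a$,
and $\E H_0\preceq2^9U_X$.

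It remains to prove H2. Let $e$ be accepted and live at stage $i$. If $i(e)>i$,
then $c_e/2\le\theta_i(z)\le\vol_i(z)\theta_i(z)/\Gamma_i$ at both nodes $z$ of
its position. If $i(e)=i$, then its position is a loop, or $c_e$ is at most
$1/\Gamma_i$ times the weight of its group. In all cases, the added edges show
that the arcs which $e$ contributes to $\Lambda^{(i)}$ have a form $U$ bounded by
$\rho^{i^2}T_{i^2}$. By Lemma~\ref{lem:path}, the middle arc, if present, has a
form $U$ bounded by $3Q_{e,(i+1)^2}$. Iterating and using $3\gamma\rho\le1$, we
get
\[
Q_{e,i^2}\preceq\sum_{l\ge i}3^{l-i}\rho^{l^2}T_{l^2}
\preceq(3\gamma\rho)^{i^2}H_{i^2}.
\]
For any other age $a$, with $i=\lceil\sqrt a\,\rceil$, we have
$Q_{e,a}\preceq3Q_{e,i^2}\preceq3(3\gamma\rho)^aH_a$.
\end{proof}

A round cannot afford to visit every arc at every stage. We avoid this with two
classical data structures.
\begin{itemize}
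\item \emph{Alias tables} \cite{vose}. After $O(k)$ operations on $k$ positive
numbers, one can draw an index with probability proportional to its number in
$O(1)$ operations.
\item \emph{Static tree set union} \cite{gt}. Let a rooted tree with $k$ nodes be
given in advance, with all nodes unlinked. Any sequence of $k'$ operations of the
types ``link $v$ to its parent'' and ``find the nearest ancestor of $v$,
possibly $v$ itself, that is not linked to its parent'' can be executed in time
$O(k+k')$.
\end{itemize}

\begin{lemma}\label{lem:impl}
A round costs $O(|X|+n_X)$ expected operations, and its tower satisfies H4.
\end{lemma}
\begin{proof}
We store the forest of pairs $(i,z)$, $z\in N_i$, given by the maps $p_i$. Each
node keeps its volume and an alias table for the volumes of its children. A
uniform end is drawn by descending the forest, and its usefulness and target are
found by climbing from both ends of its arc. This costs $O(i+1)$ operations.
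Stage $i$ therefore costs $O((i+1)s_i^2|N_i|)$, and by \eqref{eq:nodes} the
expected total is $O(n_X)$.

Once the forest is complete, we add a root and process the arcs in decreasing
order of $\hat c_e$. Before treating a value $\hat c$, we link all nodes with
threshold $\hat c$ to their parents. No further sorting is needed, because each
positive threshold is the value of a known arc. For $e=(u,v)$, the queries from
$(0,u)$ and $(0,v)$ return the first stages at which the respective thresholds
are below $\hat c_e$. The smaller of these stages is $i(e)$.

One depth-first traversal, with the current path kept in an array, finds the last
positions of all arcs. A bucket sort of these pairs, together with the listed
pairs, forms the groups and decides acceptance. To obtain the merged weights of
the arcs $(z,p_i(z))$, place $c_e$ at $(0,u)$ and $-c_e$ at $(i(e),\pi_{i(e)}u)$
for each accepted $e=(u,v)$, and take subtree sums. The arcs $(p_i(z),z)$ are
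treated in the same way with $v$. These steps are linear in $|X|$ and in the size
of the forest and lists.

Copies and detours are found by climbing the forest. The two bounds in H4 hold
because there are at most $|X|$ groups and the construction stops when
$\Gamma_i>2|X|$.
\end{proof}

\subsection{The remaining arcs}
The arcs that no round accepts stay explicit. We move almost all of them onto a
small set of vertices, where the elimination will not touch them.

\begin{lemma}\label{lem:last}
Over any network $X$ one can draw, in $O(|X|+n_X)$ operations, a tower with
$P_1$, $\Lambda_1$ and $C_2$ empty, $\E T_0\preceq19U_X$ and
$\E|C_1|\le\rho n_X$. The network $\Lambda_0$ consists of $O(n_X)$ arcs and of at
most $|X|$ further arcs with both ends in $C_1$.
\end{lemma}
\begin{proof}
Put $q=\rho/2$ and $t=4/q^2$. For $u\ne v$ let $w_{uv}$ be the total weight of
the arcs between $u$ and $v$, in both directions. Let $\theta_u$ be the $t$-th
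largest $w_{uv}$, or $0$ if $u$ has fewer than $t$ neighbours. An arc $(u,v)$ is
light if $w_{uv}\le\min\{\theta_u,\theta_v\}$. After merging, there are at most
$2tn_X$ other arcs, and they are their own detours.

Mark each vertex independently with probability $q$. If $\theta_u>0$, put
$\omega_{uv}=\min\{w_{uv},\theta_u\}$ and
$\omega_u=\sum_v\omega_{uv}\ge t\theta_u$. The sum of $\omega_{uv}$ over the
marked $v$ has mean $q\omega_u$ and variance at most $q\omega_u^2/t$. By
Chebyshev's inequality it is below $q\omega_u/2$ with probability at most
$4/(qt)=q$. In that case we set $\pi(u)=u$. Otherwise we draw $\pi(u)$ among the
marked $v$, with probability proportional to $\omega_{uv}$. The range $C_1$ of
$\pi$ has expected size at most $2qn_X$. For $v\ne u$, the event $\pi(u)=v$
requires $v$ to be marked, so its probability is at most $2\omega_{uv}/\omega_u$.

A light arc $(u,v)$ receives the detour $u\to\pi(u)\to\pi(v)\to v$. The first and
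last arcs of these detours merge into at most $2n_X$ arcs. We place all detours
in $\Lambda_0$. Fix $x$, and put $\Psi=2\|x\|_{U_X}^2$ and
$\Phi=\sum_u\omega_u(x_u-x_{\pi(u)})^2$. Then $\E\Phi\le4\Psi$. The light arcs at
$u$ have total weight at most $\omega_u$, so
$\|x\|_{T_0}^2\le\frac32\Psi+2\Phi$. This gives $\E T_0\preceq19U_X$. The cost is
linear because $t$ is a constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
Perform $R$ rounds, each on the arcs rejected by the previous one. By
Lemma~\ref{lem:reject}, at most $2^{-R}|X|+O(n_X)$ arcs remain in expectation.
Apply Lemma~\ref{lem:last} to them; its tower satisfies H2 because
$Q_{e,0}\preceq T_0=H_0$. Now add the networks of the $R+1$ towers age by age,
and take the unions of their sets $C_a$. The result is a tower over $X$. Each
input is a subnetwork of $X$, so H1--H4 and the cost bound follow from
Lemmas~\ref{lem:round}--\ref{lem:last}.
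\end{proof}

\section{Prolongation and restriction operators}\label{sec:transfer}
In this section we prove Proposition~\ref{prop:elim} and use its notation. We
begin with a single elimination step. Drop all loops, and fix $\Delta\ge1$. A
\emph{candidate} is a vertex of $V\setminus\Xi$ with at most $\Delta$ incident
arcs. Its incoming and outgoing weights both equal $d_u=M_{uu}>0$.

\begin{lemma}\label{lem:F}
In linear time one can find a set $F$ containing at least $1/16$ of the
candidates, such that for each $u\in F$ the arcs between $u$ and $F$ have total
weight at most $d_u/2$.
\end{lemma}
\begin{proof}
Let there be $n'$ candidates. Give an arc $e$ between candidates $u$ and $v$ the
cost $c_e(1/d_u+1/d_v)$. The total cost is at most $2n'$. Colour the candidates
one by one with eight colours, each time minimizing the cost of the new
monochromatic arcs. These arcs then cost at most $n'/4$ in total. So at most
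$n'/2$ candidates $u$ have monochromatic weight above $d_u/2$. Let $F$ be the
largest colour class among the others.
\end{proof}

\begin{lemma}\label{lem:step}
Let $F$ be as above and $V'=V\setminus F$. One can construct $G'$, $\Res$ and
$\Pro$ such that $\dv G'=\dv G$, the matrix $W'$ is positive definite, and
\[
\|y^*\|_{W'}\le4\|x^*\|_W,\qquad
\|\Pro(g,y)-x^*\|_W\le2\|y-y^*\|_{W'}+\varepsilon_0\|x^*\|_W .
\]
The network $G'$ consists of the arcs of $G$ with no end in $F$ and of $O(k)$ new
arcs. The bounds on cost and weights of Proposition~\ref{prop:elim} hold. Hidden
constants depend only on $\Delta$ and $\varepsilon_0$.
\end{lemma}
\begin{proof}
Write $M_{FF}=D_F-A_F$ with $D_F=\operatorname{diag}(d_u)$. The $u$-th row and
column sums of $A_F\ge0$ are at most $d_u/2$. By the Schur test,
\begin{equation}\label{eq:jacobi}
\|D_F^{-1/2}A_FD_F^{-1/2}\|\le\tfrac12,\qquad
\tfrac12D_F\preceq W_{FF}\preceq\tfrac32D_F .
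\end{equation}
For $u\in F$ let $\bar u$ be the head of a heaviest arc from $u$ to
$V'\cup\{o\}$. This arc has weight at least $d_u/(2\Delta)$. For $u\notin F$ put
$\bar u=u$. Since $U_G\preceq W$, every $x$ satisfies
\begin{equation}\label{eq:local}
\sum_{u\in F}d_u(x_u-x_{\bar u})^2\le4\Delta\|x\|_W^2,\qquad
\|(Mx)_F\|^2_{D_F^{-1}}\le2\|x\|_W^2 .
\end{equation}
The second bound follows from \eqref{eq:row} and the Cauchy--Schwarz inequality.

\emph{The exact Schur complement.}
Let $\Sigma$ be the Schur complement of $M$ on $V'$. Let $Iy$ and $I_*y$ be the
extensions of $y\in\R^{V'}$ with $(MIy)_F=0$ and $(M^TI_*y)_F=0$. Then
\[
|y|^2:=\Sigma(y,y)=\|Iy\|_W^2=\|I_*y\|_W^2,\qquad \Sigma x^*_{V'}=I_*^Tg .
\]
For any $x$, the vector $z=x-Ix_{V'}$ is supported on $F$, and $(Mz)_F=(Mx)_F$.
By \eqref{eq:jacobi} and \eqref{eq:local},
$\|z\|_W^2=z^TMx\le2\|z\|_W\|x\|_W$. Hence
\begin{equation}\label{eq:growth}
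|x_{V'}|\le3\|x\|_W .
\end{equation}

An \emph{excursion} of order $l\ge0$ is a walk along arcs $e_0,\dots,e_l$ through
vertices $v_0,\dots,v_{l+1}$, where $v_1,\dots,v_l\in F$ and
$v_0,v_{l+1}\notin F$. Its weight is
$c_{e_0}\cdots c_{e_l}/(d_{v_1}\cdots d_{v_l})$. Consider the excursions in which
a given arc $e$ is preceded by $l_1$ arcs and followed by $l_2$ arcs. Because $G$
is balanced on $F$, their total weight is $c_e$ times the product of two
probabilities. These are the probability that the backward random walk from the
tail of $e$ is first outside $F$ after $l_1$ steps, and the corresponding
probability for the forward walk from its head and $l_2$ steps. Each step leaves
$F$ with probability at least $1/2$. Counting multiplicities, it follows that the
excursions through $e$ have total weight $c_e$, and that those of order $l$ have
total weight at most $(l+1)2^{2-l}c_e$.

Let $G_\infty$ be the countable network with one arc $(v_0,v_{l+1})$ for each
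excursion, carrying its weight. Outside $F$ it has the same incoming and outgoing
weights as $G$. The Neumann series for $M_{FF}^{-1}$ therefore gives
$\Sigma=L_{G_\infty}+Y$.

\emph{The coarse network.}
Put $\eta=\varepsilon_0/7\le1/14$, and choose $\ell$, depending only on $\Delta$
and $\varepsilon_0$, so that
\[
30\Delta\sum_{l>\ell}(l+1)^22^{2-l}\le\eta,\qquad2^{-\ell}\sqrt{8\Delta}\le\eta .
\]
We obtain $G'$ from $G_\infty$ by replacing the arc of each excursion of order
$l>\ell$ by the detour $\bar v_0\to\bar v_1\to\dots\to\bar v_{l+1}$. This
preserves the divergence. The detours merge into at most one arc $(\bar u,\bar v)$
for each arc $e=(u,v)$ with an end in $F$. Its weight is $c_e$ minus the weight
of the excursions of order at most $\ell$ through $e$. There are at most
$k\sum_{l\le\ell}\Delta^l$ excursions of order between $1$ and $\ell$, so $G'$
has $O(k)$ new arcs and can be computed in linear time.

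No new weight exceeds the largest old one. Every vertex of $F$ has an arc from
and an arc to the complement of $F$. An excursion of order above $\ell$ through
$e$ can thus be shortened, if necessary, to one through $e$ of order between
$\ell+1$ and $2\ell+2$. So each nonzero new weight is at least the weight of an
excursion of bounded order. This proves the bound on the exponents.

By \eqref{eq:local}, every $x\in\R^V$ satisfies
\[
\sum_{e=(u,v)}c_e(x_{\bar u}-x_{\bar v})^2\le3(2+8\Delta)\|x\|_W^2
\le30\Delta\|x\|_W^2 .
\]
Let $Q_\omega$ be the form $U$ of the detour of an excursion $\omega$ of order
$l(\omega)>\ell$. The bound on the weight of the excursions through an arc and
the choice of $\ell$ give
$\sum_\omega2(l(\omega)+1)\|x\|^2_{Q_\omega}\le\eta\|x\|_W^2$. We use this with
$x=Iy$ and $x=Iy'$. Lemma~\ref{lem:path} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:schur}
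|(\Sigma-M')(y,y')|\le\eta|y|\,|y'|,\qquad
(1-\eta)|y|^2\le\|y\|_{W'}^2\le(1+\eta)|y|^2 .
\end{equation}

\emph{The transfer operators.}
To compute $\Pro(g,y)$, start from $x_u=y_{\bar u}$ and apply $\ell$ Jacobi
sweeps to the equations $(Mx)_F=g_F$, keeping $x_{V'}=y$. The limit of this
iteration is $x^\infty=x^*+I(y-x^*_{V'})$. The initial error on $F$ is bounded by
applying \eqref{eq:local} to $x^\infty$. With \eqref{eq:jacobi} this gives
\begin{equation}\label{eq:pro}
\|\Pro(g,y)-x^\infty\|_W\le2^{-\ell}\sqrt{6\Delta}\,\|x^\infty\|_W
\le\eta\|x^\infty\|_W .
\end{equation}
Let $\widetilde I_*y$ be the result of the same procedure for $M^T$ with zero
right-hand side, and set $\Res(g)=\widetilde I_*^Tg$. Both maps are products of a
bounded number of sparse matrices. The vector $(\widetilde I_*-I_*)y$ is
supported on $F$, and its $D_F$-norm is at most $2^{-\ell}\sqrt{4\Delta}\,|y|$.
The second bound in \eqref{eq:local} then gives
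\[
|y^T(\Res(g)-\Sigma x^*_{V'})|\le\eta|y|\,\|x^*\|_W\qquad\text{for all }y.
\]
We test the identity
$M'(y^*-x^*_{V'})=(\Res(g)-\Sigma x^*_{V'})+(\Sigma-M')x^*_{V'}$ with
$y^*-x^*_{V'}$. By \eqref{eq:growth} and \eqref{eq:schur},
\[
|y^*-x^*_{V'}|\le\frac{4\eta}{1-\eta}\|x^*\|_W\le5\eta\|x^*\|_W .
\]
Hence $\|y^*\|_{W'}\le\sqrt{1+\eta}\,(3+5\eta)\|x^*\|_W\le4\|x^*\|_W$. Finally,
\eqref{eq:pro} gives
\[
\|\Pro(g,y)-x^*\|_W\le(1+\eta)|y-x^*_{V'}|+\eta\|x^*\|_W
\le2\|y-y^*\|_{W'}+7\eta\|x^*\|_W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:elim}]
Apply Lemma~\ref{lem:step} $16R$ times and compose the transfer operators. Before
step $t$, at most $B_tk$ arcs have an end outside $\Xi\cup\{o\}$, where $B_0=1$
and $B_t$ depends only on the parameters of the earlier steps. We take
$\Delta=2B_t/\zeta$ in step $t$. Of the $n_t$ vertices outside $\Xi\cup\{o\}$,
all but at most $\zeta k$ are then candidates, so
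$n_{t+1}\le\frac{15}{16}n_t+\frac1{16}\zeta k$. Since $(15/16)^{16R}\le2^{-R}$,
we obtain \eqref{eq:elimsize}. Iterating the two estimates of the lemma and using
$\sum_{t<16R}8^t\le8^{16R}$ gives \eqref{eq:elimerr}.
\end{proof}

\section{Convergence analysis}\label{sec:conv}
We first study one coarsening step with exact products and an exact solve with
$M$. We then account for sampling and recursion.

\subsection{Convergence analysis of the two-level method}
\begin{lemma}\label{lem:contract}
Let $\widehat L$ and $M$ have positive definite symmetric parts $\widehat U$ and
$W$, and let $D$ be the skew-symmetric part of $\widehat L-M$. Suppose that, for
some $\chi\ge1$ and all $x,y$,
\begin{equation}\label{eq:hyp}
\widehat U\preceq W\preceq\chi\widehat U,\qquad
|D(x,y)|\le\|x\|_{W-\widehat U}\|y\|_{\widehat U}.
\end{equation}
Then $\|x-M^{-1}\widehat Lx\|_W\le(1-\frac1{2\chi})\|x\|_W$ for all $x$.
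\end{lemma}
\begin{proof}
Put $B=W-\widehat U$ and $x'=x-M^{-1}\widehat Lx$, so that $Mx'=(B-D)x$. We test
with $x'$ and use $D(x',x')=0$:
\begin{align*}
\|x'\|_W^2&=B(x,x')-D(x-x',x')\\
&\le\tfrac12\big(\|x\|_B^2+\|x'\|_B^2-\|x-x'\|_B^2\big)
+\tfrac12\|x-x'\|_B^2+\tfrac12\|x'\|_{\widehat U}^2
=\tfrac12\|x\|_B^2+\tfrac12\|x'\|_W^2 .
\end{align*}
Thus $\|x'\|_W^2\le\|x\|_B^2\le(1-1/\chi)\|x\|_W^2$.
\end{proof}

\begin{lemma}\label{lem:compare}
For every realization of the towers, the matrices in \eqref{eq:M} satisfy
$U_j\preceq\widehat U$ and \eqref{eq:hyp} with $\chi=\kappa$.
\end{lemma}
\begin{proof}
For a single tower put $H'_a=\gamma^{-a}U_{\Lambda_a}+H_{a+1}$. By
\eqref{eq:tower},
\[
H'_a\preceq H_a=H'_a+\gamma^{-a}U_{P_{a+1}}\preceq(1+3\gamma)H'_a
\preceq\tfrac\beta2H'_a .
\]
Let $H=\sum_{i\le j}\beta^aH^i_a$. By construction
$W=\alpha\sum_{i\le j}\beta^{a+1}(H^i_a)'$, and hence
$2\alpha H\preceq W\preceq\alpha\beta H$. On the other hand,
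\[
\widehat U=U_{X_j}+\sigma H_0^j+\alpha\sum_{i<j}\beta^aH^i_a .
\]
Since $U_{X_j}\preceq3H_0^j$, $\sigma\le1$ and $\alpha\ge4$, we have
$\sigma H\preceq\widehat U\preceq\alpha H$. Therefore
$W-\widehat U\succeq\alpha H$ and $W\preceq(\alpha\beta/\sigma)\widehat U$.
Finally, $D=\sum_{i\le j}D^i_a$ and $T_a\preceq\beta^aH_a$. By \eqref{eq:tower}
and $\alpha\sigma=9$,
\[
|D(x,y)|\le3\|x\|_H\|y\|_H\le\|x\|_{W-\widehat U}\|y\|_{\widehat U}.\qedhere
\]
\end{proof}

\subsection{Convergence analysis of the multilevel cycle}
\begin{lemma}\label{lem:noise}
Fix the towers and a vector $x$. With expectations taken over the samples in
\eqref{eq:sample},
\[
\rms{[L_jx]-L_jx}_{U_j^{-1}}\le\tau\|x\|_{U_j},\qquad
\rms{[\widehat Lx]-\widehat Lx}_{W^{-1}}\le\tau\|x\|_W .
\]
\end{lemma}
\begin{proof}
Let $B$ stand for $U_j$ or $W$, respectively. Every tower that enters the product
satisfies $H_b\preceq B$ for all $b$ not smaller than its age. Let $Z$ be
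$U_{P_b}$ or $D_b$. Lemma~\ref{lem:path} gives
$|Z_e(x,y)|\le3\|x\|_{Q_{e,b}}\|y\|_{Q_{e,b}}$. We apply H2 to $y$, and the bound
$\sum_eQ_{e,b}\preceq T_b\preceq\gamma^bB$ to $x$:
\[
\sum_e\|Z_ex\|^2_{B^{-1}}\le27(3\gamma\rho)^b\sum_e\|x\|^2_{Q_{e,b}}
\le27(3\gamma^2\rho)^b\|x\|_B^2 .
\]
The estimator \eqref{eq:sample} is unbiased, so its mean square error is at most
$|X|/k_b$ times this sum. Since $12\gamma^2\rho K\le(2\beta)^{-2}$, its root mean
square error is at most $\frac\tau{8\alpha}(2\beta)^{-b}\|x\|_B$. By
\eqref{eq:expand}, the tower of age $a$ contributes at most
\[
(1+\alpha\beta^a)\,\frac{2\tau}{8\alpha}(2\beta)^{-a}\|x\|_B
\le\frac\tau2\,2^{-a}\|x\|_B .
\]
Summing over $a\ge0$ concludes the proof.
\end{proof}

\begin{theorem}\label{thm:conv}
For every level of depth $j\le J$ and every $g$, the vector $x^*=L_j^{-1}g$
satisfies
\[
\rms{\MG(j,g)-x^*}_{U_j}\le\varepsilon_0\|x^*\|_{U_j}.
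\]
The expectation is over the random choices made during the call.
\end{theorem}
\begin{proof}
We use downward induction on $j$. The claim is trivial if $j=J$ or
$V_j=\emptyset$. Every sampled product and every recursive call uses fresh
randomness. Lemma~\ref{lem:noise} and the induction hypothesis can therefore be
applied conditionally on all earlier choices.

\emph{The inner loop.}
Fix $r$ and the tower drawn in step 2(b). By the induction hypothesis and
\eqref{eq:elimerr}, for a given $s$ we have
\[
\rms{\Pro(s,y)-M^{-1}s}_W\le2\cdot8^{16R}\varepsilon_0\|M^{-1}s\|_W
=\frac1{16\kappa}\|M^{-1}s\|_W .
\]
Let $z^*=\widehat L^{-1}r$, let $z_t$ be the iterates, and put $e_t=z^*-z_t$. Then
$M^{-1}s=M^{-1}\widehat Le_t+\xi_t$, where $\rms{\xi_t}_W\le\tau\rms{z_t}_W$ by
\eqref{eq:lax} and Lemma~\ref{lem:noise}. Lemmas~\ref{lem:contract} and
\ref{lem:compare} give
\begin{align*}
\rms{e_{t+1}}_W&\le\Big(1-\frac1{2\kappa}\Big)\rms{e_t}_W+\tau\rms{z_t}_W
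+\frac1{16\kappa}\big(2\rms{e_t}_W+\tau\rms{z_t}_W\big)\\
&\le\Big(1-\frac1{4\kappa}\Big)\rms{e_t}_W+2\tau\|z^*\|_W ,
\end{align*}
where we used $\rms{z_t}_W\le\rms{e_t}_W+\|z^*\|_W$ and $\tau\le1/(16\kappa)$. By
the choice of $\nu$ and $\tau$, the final iterate $z$ satisfies
\begin{equation}\label{eq:inner}
\rms{z-z^*}_W\le\Big(\frac1{16\kappa}+8\kappa\tau\Big)\|z^*\|_W
\le\frac1{8\kappa}\|z^*\|_W\le\frac18\|z^*\|_{\widehat U}.
\end{equation}

\emph{Averaging over the new tower.}
Now fix only $r$, which is computed before the tower is drawn, and put
$d=L_j^{-1}r$. We have $\widehat L(d-z^*)=\sigma H_0^jd$ and
$\sigma H_0^j\preceq\widehat U$. Testing with $d-z^*$ gives
\[
\|d-z^*\|_{\widehat U}\le\|d\|_{\sigma H^j_0},\qquad\text{and hence}\qquad
\|z^*\|_{\widehat U}\le\|d\|_{U_j}+2\|d\|_{\sigma H_0^j}.
\]
By H1 and $U_{X_j}\preceq U_j$, we have
$\E\|d\|^2_{\sigma H_0^j}\le\frac1{64}\|d\|^2_{U_j}$. Together with
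\eqref{eq:inner} and $U_j\preceq\widehat U\preceq W$, this yields
\[
\rms{z-d}_{U_j}\le\Big(\frac18\cdot\frac54+\frac18\Big)\|d\|_{U_j}
\le\frac13\|d\|_{U_j}.
\]

\emph{The outer loop.}
Let $x_t$ be the outer iterates, and now put $e_t=x^*-x_t$. Then $d=e_t+\xi_t$
with $\rms{\xi_t}_{U_j}\le\tau\rms{x_t}_{U_j}$, and $e_{t+1}=(d-z)-\xi_t$.
Therefore
\[
\rms{e_{t+1}}_{U_j}\le\frac13\rms{e_t}_{U_j}+\frac{4\tau}3\rms{x_t}_{U_j}
\le\frac12\rms{e_t}_{U_j}+\frac{4\tau}3\|x^*\|_{U_j}.
\]
After $p$ steps the relative error is at most $2^{-p}+3\tau\le\varepsilon_0$.
\end{proof}

\section{Computational cost}\label{sec:cost}
\subsection{Implementation details}
The levels do not depend on the right-hand sides or on the samples in
\eqref{eq:sample}. Along every branch of the recursion they have the same law,
namely that of repeated coarsening of the finest level. Put $n_j=\E|V_j|$ and
$m_j=\E|X_j|$, counting sizes as zero once the recursion has stopped. After
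enlarging $m$ by a constant factor, we may assume $n_0,m_0\le m$.

\begin{lemma}\label{lem:size}
There is an absolute constant $\zeta$ for which $n_j\le mK^{-j}$ and
$m_j\lesssim mK^{-j}$ for all $j$.
\end{lemma}
\begin{proof}
Put $\bar n_j=\sum_{i\le j}\rho^{j-i}n_i$. A tower is drawn at depth $i$ only if
$V_i\ne\emptyset$, in which case $|V_i|+1\le2|V_i|$. The exceptional arcs in H3
have both ends in $\Xi\cup\{o\}$. In the coarsening step at depth $j$ we thus
have
\[
\E|\Xi|\le2(R+1)\rho\,\bar n_j\le\frac{\bar n_j}{8K},\qquad
\E k\le c_1\bar n_j,\qquad\E|G|\le2^{1-R}m_j+c_1\bar n_j .
\]
Here $c_1\ge1$ depends only on $R$ and $\rho$. We choose $\zeta=1/(8c_1K)$. Since
$2^{-R}=1/(4K)$, estimate \eqref{eq:elimsize} gives
\[
n_{j+1}\le\frac{n_j+\bar n_j}{4K},\qquad m_{j+1}\le\frac{m_j}{2K}+C\bar n_j .
\]
If $n_i\le mK^{-i}$ for all $i\le j$, then $\bar n_j\le2mK^{-j}$ because
$\rho K\le1/2$. The first claim follows by induction, and the second by summing a
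geometric series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:reduce} we may take $A=L_0$. Starting from $x=0$, we repeat
$x\leftarrow x+\MG(0,g-Ax)$ with exact residuals. By Theorem~\ref{thm:conv}, each
step at least halves the root mean square error, so
$\lceil\log_2(1/\varepsilon)\rceil$ steps suffice. It remains to show that one
cycle costs $O(m)$ expected operations.

\emph{Work within a call.}
Vertices keep their original names. One global table translates them into
consecutive indices, and it is updated in $O(|V_j|)$ operations whenever control
passes to a call at depth $j$. By H4, a tower of age $a$ over a network $X$
contributes to a sampled product a cost of order
\[
\sum_{b\ge a,\ C_b\ne\emptyset}\big(|\Lambda_b|+(b+1)k_b\big).
\]
For these $b$ we have $k_b\lesssim|C_b|+(4K)^{-b}|X|$. By H3 and
$\rho\le1/(4K)$, the sum has expectation $O((|X|+n_X)(2K)^{-a})$. By
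Propositions~\ref{prop:tower} and \ref{prop:elim} and Lemma~\ref{lem:size}, the
expected work in a call at depth $j<J$, apart from sorting and recursive calls,
is therefore of order
\[
(j+1)n_j+\sum_{i\le j}(m_i+n_i)(2K)^{-(j-i)}\lesssim(j+1)mK^{-j}.
\]
There are at most $(p\nu)^j$ such calls. By \eqref{eq:index}, their total expected
cost is $O(m)$.

\emph{Sorting.}
Parallel arcs are merged, so $|X_j|\le(m+1)^2$ always. The weights in a tower are
at least the smallest weight of the underlying network, and at most $m^{O(1)}$
times the largest. The factors $(\lambda_a\pm1)/2$ lie between $1$ and
$m^{O(1)}$, since $a\le J$. Let $h_j$ bound $|\log_2c_e|$ on $X_0,\dots,X_j$.
Proposition~\ref{prop:elim} allows us to take $h_{j+1}\lesssim h_j+\log m$. By A2
and $J\lesssim\log m$, all exponents are integers of size $m^{O(1)}$. Radix sort
with base $\lceil\sqrt m\,\rceil$ thus sorts $X_j$ in $O(|X_j|+\sqrt m)$
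operations. The expected number of calls with $V_j\ne\emptyset$ is at most
\[
\sum_j(p\nu)^j\min\{1,mK^{-j}\}\le\sqrt m\sum_j(p\nu)^jK^{-j/2}\le2\sqrt m .
\]
So sorting also costs $O(m)$ in expectation.

\emph{The coarsest level.}
By H4, assembling $L_J$ and solving by Gaussian elimination costs $O(m^4)$. This
is needed only if $V_J\ne\emptyset$, which has probability at most $mK^{-J}$. The
expected total is of order $(p\nu)^Jm^5K^{-J}\le m^5K^{-J/2}\le m$.
\end{proof}

\subsection{Application to the Virtual Element Method}
\begin{proof}[Proof of Theorem~\ref{thm:vem}]
Hidden constants in this proof may depend on $q$. Let $\operatorname{osc}v$ be
the largest difference between two vertex values of $v$ on $E$. By A3,
$|\partial E|\lesssim\delta_E^{d-1}$ and $|E|\gtrsim\delta_E^d$. The definition
of $\Pi$ gives $\delta_E|\nabla\Pi v|\lesssim\operatorname{osc}v$, and then
$|v-\Pi v|\lesssim\operatorname{osc}v$ on $\partial E$. Conversely,
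$\operatorname{osc}v\le\delta_E|\nabla\Pi v|+2\max_i|(v-\Pi v)(\mathbf x_i)|$.
Hence $U_h$ is spectrally equivalent to the graph Laplacian
\[
\bar U(v,v)=\sum_E\mu_E\delta_E^{d-2}
\sum_{\{\mathbf x_i,\mathbf x_l\}\subset\partial E}
\big(v(\mathbf x_i)-v(\mathbf x_l)\big)^2 .
\]
The same estimates show that the nodal basis functions satisfy
$|b_E(\varphi_l,\varphi_i)|\lesssim\|\mathbf w\|_{L^\infty(E)}\delta_E^{d-1}
\lesssim\mu_E\delta_E^{d-2}$.

For the moment, let $\bar U$ and $S_h$ include the boundary vertices. We have
$b_E(1,v)=0$ and, since $\mathbf w$ is divergence-free,
$b_E(v,1)=\int_{\partial E}(\mathbf w\cdot\mathbf n)v$. These integrals cancel in
the sum over $E$ if $v$ vanishes on $\partial\Omega$. Thus the row and column
sums of $S_h$ vanish at every interior vertex. Take a constant $\lambda$ so large
that $U_h\preceq\lambda\bar U$ and $|(S_h)_{il}|\le\frac\lambda2|\bar U_{il}|$ for
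$i\ne l$. Then the restriction $A$ of $\lambda\bar U+S_h$ to the interior
vertices satisfies A1 and A2, with $m$ of order $N$.

The matrices $A_h$ and $A$ have the same skew-symmetric part. The symmetric part
$W$ of $A$ satisfies $U_h\preceq W\preceq\chi U_h$ with $\chi\lesssim1$. By
Lemma~\ref{lem:contract}, the iteration $v\leftarrow v+A^{-1}(g-A_hv)$ contracts
the error in the $W$-norm by the factor $1-1/(2\chi)$. In particular, each
correction is at most twice as large as the error. We replace $A^{-1}$ by the
solver of Theorem~\ref{thm:main} with accuracy $1/(8\chi)$. The root mean square
error then contracts by the factor $1-1/(4\chi)$, at an expected cost of $O(N)$
per step. Hence $O(\log(1/\varepsilon))$ steps suffice.
\end{proof}

\section{Conclusions}\label{sec:concl}
We have proved that linear systems that are diagonally dominant by rows and
columns, and in particular Eulerian Laplacian systems, can be solved in
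$O(m\log(1/\varepsilon))$ expected operations. For fixed accuracy this is
proportional to the cost of reading the matrix. The solver is an
agglomeration-based multigrid cycle that builds its own hierarchy, and the
required properties of that hierarchy are proved. For the lowest order VEM it
gives linear complexity under assumptions on the fine elements alone.

The result is a complexity theorem. Its constants are far too large for
computation, and we report no numerical experiments. The analysis assumes exact
arithmetic. The hierarchy is redrawn during the iteration, so the method does not
produce the fixed, spectrally equivalent preconditioner asked for in
\cite[Problem 2.3]{simons}. We do not know whether such a preconditioner can be
built in linear time, or whether Theorem~\ref{thm:main} has a deterministic
counterpart.

\end{document}
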